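\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\G}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Eff}{\mathrm{Eff}}
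\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\git}{/\!\!/}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{Quasimaps to fiber products and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oh's mirror theorem for split flag bundles concerns a fibration pulled back from a product $P$ of projective spaces. We prove a mirror theorem for the transversal pullback of any morphism from a smooth projective variety to $P$. The fibers may vary and may be singular, and no group has to act. The theorem says that a Hadamard product sends the Lagrangian cones of $Y$ and $Z$ into that of $Y\times_PZ$. We also prove versions over products of Grassmannians, in every genus, and in quantum $K$-theory.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

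A mirror theorem for a smooth complex projective variety $X$ produces an explicit series, the \emph{$I$-function}, on Givental's Lagrangian cone of $X$. When $X$ is fibered over $Y$, one wants this series to be built from the $J$-function of $Y$. Elezi \cite{E} conjectured such a formula for projectivised sums of line bundles. Brown \cite{B} proved one for toric bundles, and Oh \cite[Theorem 1.1]{O} for partial flag bundles, associated with sums of line bundles. The splitting hypothesis was later removed by Iritani and Koto \cite{IK}, Koto \cite{Ko}, and Ciocan-Fontanine and Koto \cite{CKo}.

In all these results the fibration is locally trivial and its fiber is a GIT quotient. Oh's moduli spaces use the fact that a split flag bundle is pulled back from a product of projective spaces. We show that this fact alone suffices for a mirror theorem. The morphism being pulled back may have fibers which vary in moduli, become singular, jump in dimension or are empty.

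\subsection*{$g=0$ Gromov--Witten theory}
Cohomology has coefficients in a fixed supercommutative $\QQ$-algebra. A \emph{Novikov monoid} for $X$ is a commutative monoid $\Gamma$ with homomorphisms $\Eff(X)\to\Gamma$ and $|\cdot|:\Gamma\to\NN$. We require that $|\cdot|$ has finite fibers, vanishes only at $0$, and induces on $\Eff(X)$ the degree for a very ample line bundle. For $\beta\in\Gamma$, the space $\Mb_{g,n}(X,\beta)$ is the union over the curve classes which map to $\beta$. Formal parameters are included by adding factors $\NN$ to $\Gamma$.

For an even series $t(z)\in H^*(X)[z][\![\Gamma]\!]$ with no $q^0$-term, put
\begin{equation}\label{J}
J_X(t):=1+\frac{t(-z)}{z}+\sum_{k,\beta}\frac{q^\beta}{k!}\,\ev_{1*}\left(\frac{\prod_{i=2}^{k+1}\ev_i^*t(\psi_i)\cap[\Mb_{0,1+k}(X,\beta)]^{\vir}}{z(z-\psi_1)}\right).
\end{equation}
Let $\cL_X$ be the set of all these series. Thus $I\in\cL_X$ means that $-zI(-z)$ lies on the Lagrangian cone of \cite{CG}. For an integer $c$ we write
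\[
\br{x}_c:=\frac{\prod_{i\le c}(x+iz)}{\prod_{i\le0}(x+iz)}.
\]

\subsection*{The main result}
Let $P=\prod_{j=1}^h\PP^{n_j-1}$, with hyperplane classes $H_j$. Let $Y\to P\leftarrow Z$ be transversal morphisms from smooth projective varieties, and let
\[
X:=Y\times_PZ.
\]
Choose Novikov monoids $\Gamma_Y,\Gamma_Z$ with homomorphisms $d=(d_j)$ to $\NN^h$ which extend the multidegree in $P$, for instance $\Eff(Y)$ and $\Eff(Z)$. Then $\Gamma:=\{(\beta,\gamma):d(\beta)=d(\gamma)\}$ is a Novikov monoid for $X$. The \emph{Hadamard product} of $A=\sum q^\beta A_\beta$ and $B=\sum q^\gamma B_\gamma$ is
\[
A\star B:=\sum_{(\beta,\gamma)\in\Gamma}q^{(\beta,\gamma)}A_\beta\,B_\gamma\prod_{j=1}^h\br{H_j}_{d_j(\beta)}^{\,n_j},
\]
where all classes are pulled back to $X$.

\begin{Thm}\label{main}
For all $A\in\cL_Y$ and $B\in\cL_Z$ we have $A\star B\in\cL_X$.
\end{Thm}

In words, one multiplies the coefficients for $Y$ and $Z$ and divides by the coefficient of the $J$-function of $P$. By Kleiman's theorem, any two morphisms to $P$ become transversal after a general translation.

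When $Z$ is a toric or flag bundle over $P$, we recover the theorems of Brown and Oh (Section \ref{flags}). When $Z$ is a complete intersection in $P$, we recover quantum Lefschetz for globally generated line bundles. But $Z$ may equally be any smooth subvariety of $P$, a branched cover, a blow-up, or the total space of a degenerating family.

\subsection*{Grassmannian bases}
One would like to replace $P$ by an arbitrary base. In the above form this is impossible, already for every Grassmannian which is not a projective space (Proposition \ref{sharp}). Over Grassmannians the product has to be taken cocharacter by cocharacter, as follows.

Let $S=\prod_{j=1}^h\Gr(r_j,n_j)$, with tautological subbundles $U_j$, and let $H_{j,i}$ be the Chern roots of $U_j^\vee$. The group $\G=\prod GL_{r_j}$ acts fiberwise on $E:=\bigoplus_j\Hom(\CC^{r_j},U_j)$. Its equivariant parameters $\lambda_{j,i}$ are the weights of $(\CC^{r_j})^\vee$. Given $Y\to S$, define $J_{Y,E}(t)$ for $t\in H^*_\G(Y)[z][\![\Gamma_Y]\!]$ by multiplying the virtual classes in \eqref{J} by
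\begin{equation}\label{twist}
e_\G\big(H^1(C,f^*E(-p_1))\big).
\end{equation}
These series form a set $\cL_{Y,E}$. They are the points of the equivariant cone of the total space of $E|_Y$ which are polynomial and Weyl invariant in $\lambda$. Quantum Riemann--Roch \cite{CG} computes them from the theory of $Y$.

\begin{Thm}\label{grass}
Let $Y\to S\leftarrow Z$ be transversal and $X=Y\times_SZ$. For $A(\lambda)\in\cL_{Y,E}$ and $B(\lambda)\in\cL_{Z,E}$, the series
\begin{multline*}
\sum_{\beta,\gamma}\sum_{\kappa_{j,i}\ge0}q^{(\beta,\gamma,\bar\kappa)}A_\beta(H+\kappa z)\,B_\gamma(H+\kappa z)\\
\times\prod_{j,i}\br{H_{j,i}}_{\kappa_{j,i}}^{\,n_j}\prod_{j,i,l}\frac{\br{H_{j,i}-H_{j,l}}_{\kappa_{j,i}-\kappa_{j,l}}}{\br{H_{j,i}-H_{j,l}}_{\kappa_{j,i}}^2}
\end{multline*}
lies in $\cL_X$. Here $\bar\kappa_j=\sum_i\kappa_{j,i}$, and the Novikov monoid $\Gamma_Y\times\Gamma_Z\times\NN^h$ records the classes of a curve in $Y$, $Z$ and $S$.
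\end{Thm}

We do not obtain a formula over other bases, such as non-convex toric varieties.

\subsection*{Higher genus theory}
Both theorems come from moduli spaces $Q_{g,n}(X,\beta)$, defined in every genus. A point consists of a map to $Y$ and a map to $Z$, each with its own rational tails, lying over the same quasimap to the base. The space carries a cohomology class $\Theta$ which records the inputs $t$ of $A$ and $B$. For a series $I$, let $\mu(z)=\sum q^\beta\mu_\beta(z)$ be the part of $zI-z$ which is polynomial in $z$.

\begin{Thm}\label{higher}
Let $I$ be the series of Theorem \ref{main} or \ref{grass}. Suppose $2g-2+n\ge0$, with $\beta\ne0$ in case of equality. Then $Q_{g,n}(X,\beta)$ is a proper Deligne--Mumford (DM) stack with a perfect obstruction theory, and
\begin{multline}\label{WC}
b_*\big(\Theta\cap[Q_{g,n}(X,\beta)]^{\vir}\big)\\
=\sum_{k\ge0}\frac1{k!}\sum_{\beta_0+\dots+\beta_k=\beta}b_*\Big(\prod_{i=1}^k\ev_{n+i}^*\mu_{\beta_i}(-\psi_{n+i})\cap[\Mb_{g,n+k}(X,\beta_0)]^{\vir}\Big)
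\end{multline}
in the homology of $Q_{g,n}(\PP^N,|\beta|)\times X^n$. If both inputs $t$ vanish, we can take $\Theta=1$, and \eqref{WC} holds in the rational Chow group.
\end{Thm}

Here $Q_{g,n}(\PP^N,d)$ is the space of stable quasimaps to an ambient projective space. The map $b$ passes to $\PP^N$, turns the marking $n+i$ into a base point of length $|\beta_i|$, contracts rational tails, and evaluates at the first $n$ markings. It preserves $\psi_1,\dots,\psi_n$, so \eqref{WC} applies to descendant invariants.

We deduce the three theorems from a criterion. The notion of a \emph{model} for $X$, with its spaces $Q_{g,n}(X,\beta)$ and its $I$-function, is defined in Section \ref{models} by an initial condition, a gluing condition and a properness condition.

\begin{Thm}\label{crit}
The $I$-function of any model for $X$ equals $J_X(\mu(-z))$, and \eqref{WC} holds for the model. If $\Theta=1$, then \eqref{WC} holds in the rational Chow group.
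\end{Thm}

\subsection*{Plan of the paper}
Section \ref{Swall} proves Theorem \ref{crit}. Section \ref{Smoduli} constructs the models. Section \ref{SI} computes their $I$-functions and proves Theorems \ref{main}--\ref{higher}, as well as the analogue of Theorem \ref{main} in permutation-equivariant quantum $K$-theory (Theorem \ref{K}). Section \ref{Sapp} contains applications.

\subsection*{Relationship to earlier work}
\subsubsection*{Mirror theorems}
For $P$ a point, Theorem \ref{main} follows from Behrend's product formula \cite{Be}. In general $X$ is cut out of $Y\times Z$ by a section of a convex bundle, so \cite{CG} determines its ambient genus zero invariants in principle. That bundle usually does not split, and the point of Theorem \ref{main} is the closed formula, valid on the whole of both cones.

The expectation of a Hadamard product is not new. Galkin related projective joins to Hadamard products of $I$-functions, and Inoue \cite{In} used this for Calabi--Yau threefolds in joins of del Pezzo manifolds; see also \cite{KnS}. Doran, Kostiuk and You \cite{DKY} found Hadamard relations among the $I$-functions of toric complete intersections. To our knowledge Theorems \ref{main}--\ref{higher} are new for general $Y$ and $Z$. The substitution $\lambda=H+\kappa z$ in Theorem \ref{grass} is taken from \cite{IK,CKo}.

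\subsubsection*{Moduli spaces}
The idea of keeping the rational tails of the map to $Y$, while the quasimap lives on the contracted curve, is Oh's \cite[Section 4]{O}. We apply it to both factors.

\subsubsection*{Wall-crossing}
For GIT quotients, \eqref{WC} was conjectured by Ciocan-Fontanine and Kim \cite{CK2} and proved by Zhou \cite{Z}; see \cite{ZZ} for $K$-theory. Supekar and Tseng \cite{ST} studied wall-crossing for GIT bundles. These results do not apply to our spaces, so we prove Theorem \ref{crit} in full. Like Zhou we cross one wall at a time, but we use a degeneration in place of his master space. Its scaled tails are inspired by Woodward's affine gauged maps \cite{Wo}. An auxiliary section which may not vanish at base points appears in the work of Clader, Janda and Ruan \cite{CJR}.

\section{Wall-crossing theorem}\label{Swall}

Throughout, $(g,n)\ne(0,0)$ and $\fM_{g,n}$ is the stack of prestable curves. Derived structures serve only to keep track of obstruction theories. We use virtual pullback along quasi-smooth morphisms, which is functorial and commutes with proper pushforward \cite{M,Kh}, and virtual localisation \cite{GP,AKLPR}.

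\subsection{Quasimaps to projective space}\label{PN}
Let $\fP_{g,n}(d)$ be the stack of prestable quasimaps $(C,L,s_0,\dots,s_N)$ of degree $d$. The common zeros of the $s_j$, called base points, are finite in number and avoid nodes and markings. The length of a base point is the least vanishing order of the $s_j$ there. For $m\ge0$, a quasimap is \emph{$m$-stable} if
\begin{itemize}
\item[(a)] each base point has length at most $m$;
\item[(b)] each smooth rational component with one special point has degree greater than $m$, and each component on which $\omega_C^{\log}$ has degree $0$ has positive degree.
\end{itemize}
These form a proper DM stack $P^m_{g,n}(d)$ \cite{T,CKM}. We get stable maps for $m=0$, and $Q_{g,n}(\PP^N,d)$ for $m\ge d$.

We recall how to contract tails \cite{CK,O}. Let $\phi:C'\to C$ contract trees of rational curves to smooth unmarked points. Let $L$ be a line bundle on $C'$ of nonnegative degree on the contracted components. Each node on such a tree cuts off a subtree $T$, which sweeps out a Cartier divisor $\cE_T$ in the versal family of $C'$. The bundle $L(\sum_T\deg(L|_T)\cE_T)$ has degree $0$ on each contracted component, so it descends to $C$. Sections of $L$ descend after multiplication by the canonical section of this divisor. Thus a tree becomes a base point whose length is its degree. The construction commutes with any base change, derived or not.

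\subsection{Models}\label{models}
A \emph{model} for $X$ consists of a Novikov monoid $\Gamma$ and derived algebraic stacks $\fQ_{g,n}(\beta)$, quasi-smooth over $\fM_{g,n}$. They come with morphisms
\[
\iota:\fQ_{g,n}(\beta)\to\fP_{g,n}(|\beta|)\ \text{ over }\fM_{g,n},\qquad \ev_i:\fQ_{g,n}(\beta)\to X,
\]
and even cohomology classes $\Theta$. The base points of an object are those of its image under $\iota$. We impose three conditions.

\subsubsection{Initial condition}
The locus without base points is the derived stack of maps of class $\beta$ from prestable curves to $X$, with its usual evaluations. There $\Theta=1$, and $\iota$ is induced by an embedding $X\subset\PP^N$.

\subsubsection{Gluing condition}
The pullback of $\fQ_{g,n}(\beta)$ along the gluing map $\fM_{g,n+1}\times\fM_{0,1}\to\fM_{g,n}$ is
\[
\coprod_{\beta_0+\beta_1=\beta}\fQ_{g,n+1}(\beta_0)\times_X\fQ_{0,1}(\beta_1),
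\]
compatibly with $\iota$ and $\ev_1,\dots,\ev_n$. The class $\Theta$ pulls back to $\Theta\boxtimes\Theta$.

\subsubsection{Properness condition}
The morphism $\iota$ is proper and of DM type.

\medskip
It follows that $Q^m_{g,n}(\beta):=\iota^{-1}P^m_{g,n}(|\beta|)$ is a proper DM stack with a virtual class, and that $Q^0_{g,n}(\beta)=\Mb_{g,n}(X,\beta)$. We write $Q_{g,n}(X,\beta)$ for its value at $m\ge|\beta|$.

Let $QG_\beta$ be the fiber of $\fQ_{0,1}(\beta)$ over the curve $(\PP^1,\infty)$. Let $\CC^*$ act on $\PP^1$ with weight $z$ on $T_0\PP^1$. The fixed locus $F_\beta\subset QG_\beta$ is proper, since the corresponding locus for $\fP$ is $\PP^N$. The \emph{$I$-function} of the model is
\begin{equation}\label{Idef}
I=\sum_\beta q^\beta I_\beta,\qquad I_\beta:=\ev_{1*}\frac{\Theta\cap[F_\beta]^{\vir}}{e_{\CC^*}(N^{\vir}_{F_\beta/QG_\beta})}.
\end{equation}

\subsection{Scaled tails}
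Let $|\beta|=m\ge1$. Let $\cR_\beta$ be the stack of the following data: a smooth rational pointed curve $(T,\infty)$, an object of $\fQ_{0,1}(\beta)$ on it, a line $\Lambda$, and a vector $v\in\Lambda^\vee\otimes T^*_\infty T$. We require $v\ne0$ if there is a base point of length $m$. Then $\cR_\beta=[R_\beta/\CC^*]$, where $R_\beta$ is defined by trivialising $\Lambda$. Put $z=c_1(\Lambda)$.

\begin{Lemma}\label{tails}
The stack $R_\beta$ is proper and DM, and
\begin{equation}\label{mu}
\ev_{1*}\big(\Theta\cap[\cR_\beta]^{\vir}\big)=zI_\beta-\ev_{1*}\frac{\Theta\cap[Q^{m-1}_{0,1}(\beta)]^{\vir}}{z-\psi_1}=\mu_\beta(z).
\end{equation}
\end{Lemma}

\begin{proof}
For the first claim we may replace $\fQ$ by $\fP$. Where $s_0(\infty)\neq0$, choose a coordinate $x$ on $T\smallsetminus\infty$ and a trivialisation such that
\[
s_j=\sum_{i\le m}a_{ji}x^i,\qquad a_{0m}=1,\quad a_{0,m-1}=0.
\]
Then $x$ is unique up to scaling, which acts on $a_{ji}$ with weight $m-i$ and on $v$ with weight $1$. There is a base point of length $m$ exactly when all $a_{ji}$ with $i<m$ vanish. So evaluation at $\infty$ makes the stack a bundle of weighted projective stacks over $\PP^N$.

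Now apply virtual localisation. The divisor $v=0$ is fixed. It is $Q^{m-1}_{0,1}(\beta)$, because (b) forces the curves in this space to be irreducible. Its normal bundle has Euler class $\psi_1-z$.

On the complement, $v$ identifies $T_\infty T$ with $\Lambda^\vee$. So the complement is the quotient of $QG_\beta$ by translations, with the $\CC^*$-action used in \eqref{Idef}. Locally on $\PP^N$, the barycentre of the zeros of some $s_j$ splits $QG_\beta$ equivariantly as the product of this quotient with a line of weight $z$. Hence the fixed locus is $F_\beta$, and it contributes $zI_\beta$.

This proves the first equality. The second follows because the left side is polynomial in $z$, while the subtracted term has only negative powers of $z$.
\end{proof}

\subsection{A degeneration}\label{degen}
Fix $m\ge1$ and $(g,n,\beta)$ with $2g-2+n+d/m>0$, where $d=|\beta|$. Let $\fN$ be the stack of prestable curves whose components carry nonnegative degrees with sum $d$, satisfying (b) for $m-1$. It is \'etale over $\fM_{g,n}$ and of finite type.

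An \emph{$m$-tail} is a smooth rational component of degree $m$ whose only special point is a node. By (b), an unmarked rational tree of degree $m$ attached at one node is irreducible, so $m$-tails specialise to $m$-tails. Distinct $m$-tails are disjoint. Hence they sweep out a smooth divisor $\cE$ in the universal curve $\pi:\mathcal C\to\fN$.

Let $\fD\to\fN$ be the classical stack of sections $\sigma\in H^0(C,\cO(-\cE)|_C)$. The image of $\sigma$ in $H^0(C,\cO_C)$ is a function $\tau:\fD\to\mathbb A^1$. Let $\fD_k$ be the smooth stack of curves in $\fN$ with $k$ chosen, ordered $m$-tails $T_i$ and vectors
\[
v_i\in T^*_{p_{n+i}}C_0\otimes T^*_\infty T_i=H^0\big(T_i,\cO(-\cE)|_{T_i}(-\infty)\big).
\]
Here $C_0$ is the rest of the curve, and $p_{n+i}\in C_0$ is glued to $\infty\in T_i$. Extending the $v_i$ by zero defines a map $\nu_k:\fD_k\to\tau^{-1}(0)$.

\begin{Lemma}\label{local}
The function $\tau$ is flat. Over $\CC^*$ it is the constant family whose fiber is the locus in $\fN$ without $m$-tails. The maps $\nu_k$ are finite, and
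\[
[\tau^{-1}(0)]=\sum_{k\ge0}\frac1{k!}\,\nu_{k*}[\fD_k].
\]
\end{Lemma}

\begin{proof}
Work in a chart near a curve with $l$ $m$-tails, whose nodes have smoothing parameters $\zeta_1,\dots,\zeta_l$. Then $R\pi_*\cO_\cE=\bigoplus\cO/\zeta_i$. The ideal sequence of $\cE$ shows that $R\pi_*\cO(-\cE)$ is locally the sum of a vector bundle in degree $1$ and the complex
\[
\cO\oplus\cO^l\longrightarrow\cO^l,\qquad(\tau,v_i)\longmapsto(\tau-\zeta_iv_i)_i,
\]
in degrees $0$ and $1$. So $\fD$ is given by the equations
\begin{equation}\label{eqs}
\tau=\zeta_1v_1=\dots=\zeta_lv_l.
\end{equation}
This is a complete intersection on which the fibers of $\tau$ have constant dimension, so $\tau$ is flat. If $\tau\ne0$, then all $\zeta_i\ne0$ and $v_i$ is determined. The fiber $\tau=0$ is reduced. Its components are $\{\zeta_i=0\ (i\in J),\ v_i=0\ (i\notin J)\}$ for $J\subset\{1,\dots,l\}$, and $\nu_k$ covers each of those with $|J|=k$ exactly $k!$ times.
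\end{proof}

We extend $\fD$ to a family over $\PP^1$, constant over $\PP^1\smallsetminus0$, and keep the name. Let
\[
D\subset\fQ_{g,n}(\beta)\times_{\fM_{g,n}}\fD
\]
be the open substack where the degrees of components agree, all base points have length at most $m$, and, over $\tau=0$, \emph{the section $\sigma$ is nonzero at each base point of length $m$}. Its fiber over $\infty$ is $Q^m_{g,n}(\beta)$. Over $\tau=0$, the section $\sigma$ vanishes off the $m$-tails, and on an $m$-tail it is either zero or vanishes only at the node. Contracting all $m$-tails gives an $m$-stable quasimap, hence a morphism
\[
c:D\longrightarrow P^m_{g,n}(d)\times X^n.
\]

\begin{Lemma}\label{proper}
The stack $D$ is proper and DM.
\end{Lemma}

\begin{proof}
By the properness condition we may replace $\fQ$ by $\fP$. Then $D$ is of finite type. An automorphism group acts on the contraction through a finite group, and the kernel is finite by Lemma \ref{tails}. So $D$ is DM.

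Take a point of $D$ over $\CC(\!(\varpi)\!)$. We show that it extends uniquely after a finite base change. If $\tau$ does not specialise to $0$, this is the properness of $P^m_{g,n}(d)$. So let $0<\val\tau\le\infty$. The contraction of our point extends uniquely to an $m$-stable family $(C_0,L,s)$, and any extension in $D$ must contract to it. We may therefore work at one base point $p$ of length $m$ in the special fiber of $C_0$. An extension must have an $m$-tail over $p$, since otherwise $\sigma(p)=0$.

\emph{Case 1: an $m$-tail of the generic fiber is contracted to a point specialising to $p$.} There is only one such tail, as $p$ has length $m$. Its node persists. So an extension is obtained by gluing to $C_0$ an extension of this scaled tail, which exists uniquely by Lemma \ref{tails}.

\emph{Case 2: there is no such tail.} Write $s_j=\sum a_{ji}x^i$ in a formal coordinate at $p$. We may assume that $a_{0m}$ is a unit. Translating $x$ by Hensel's lemma, we may also assume $a_{0,m-1}=0$. Put
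\[
\rho:=\min_{j,\ i<m}\frac{\val a_{ji}}{m-i}\ \in\ (0,\infty].
\]
A family with one tail over $p$ is the blow-up of an ideal $(x-x_0,\varpi^a)$ with $a>0$. The quasimap lifts to it, with degree $m$ on the tail, exactly when all $s_j$ lie in the $m$-th power of this ideal. The lift is then unique and has no base point at the node.

In that case the ideal contains $\partial_x^{m-1}s_0$, a unit multiple of $x$, so we may take $x_0=0$. The lifting condition becomes $a\le\rho$. On the tail, with coordinate $x'=x/\varpi^a$, the sections are the reductions of $\sum_{i\le m}a_{ji}\varpi^{-a(m-i)}x'^i$. They have a base point of length $m$ exactly when $a<\rho$.

By \eqref{eqs}, $\sigma$ extends exactly when $a\le\val\tau$, and it is nonzero on the tail exactly when $a=\val\tau$. So the family lies in $D$ if and only if
\[
a=\min(\rho,\val\tau).
\]
This number is finite: if $\rho=\infty$, the generic fiber has a base point of length $m$ off the tails, so $\tau\ne0$. It is an integer after a base change. Finally, replacing base points of an $m$-stable quasimap by $m$-tails gives a curve in $\fN$.
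\end{proof}

\begin{Prop}\label{onewall}
We have
\begin{multline*}
c_*\big(\Theta\cap[Q^m_{g,n}(\beta)]^{\vir}\big)\\
=\sum_{k\ge0}\frac1{k!}\sum c_*\Big(\Theta\prod_{i=1}^k\ev_{n+i}^*\mu_{\beta_i}(-\psi_{n+i})\cap[Q^{m-1}_{g,n+k}(\beta_0)]^{\vir}\Big).
\end{multline*}
The inner sum is over $\beta_0+\dots+\beta_k=\beta$ with $|\beta_1|=\dots=|\beta_k|=m$. On the right, $c$ also turns the last $k$ markings into base points of length $m$.
\end{Prop}

\begin{proof}
The fibers of $\fD$ over $0$ and $\infty$ are rationally equivalent. Apply virtual pullback along $D\to\fD$ and Lemma \ref{local}. In the Chow group of $D$ we get
\[
[Q^m_{g,n}(\beta)]^{\vir}=\sum_k\frac1{k!}\,\nu_{k*}[D\times_\fD\fD_k]^{\vir}.
\]
On $\fD_k$ the section $\sigma$ vanishes off the chosen tails, so the rest of the object is $(m-1)$-stable. By the gluing condition, $D\times_\fD\fD_k$ is the disjoint union of the derived fiber products
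\begin{equation}\label{glued}
Q^{m-1}_{g,n+k}(\beta_0)\times_{(X\times B\CC^*)^k}\prod_{i=1}^k\cR_{\beta_i}.
\end{equation}
The first factor maps by $\ev_{n+i}$ and $\Lambda_i=T_{p_{n+i}}C_0$, so $c_1(\Lambda_i)=-\psi_{n+i}$. This map is quasi-smooth. Its virtual pullback commutes with pushforward along $\prod\cR_{\beta_i}\to(X\times B\CC^*)^k$, which is computed by \eqref{mu}. On \eqref{glued} the morphism $c$ factors through the first projection. Cap with $\Theta$ and push forward by $c$, which is proper by Lemma \ref{proper}.
\end{proof}

\subsection{Proof of Theorem \ref{crit}}
The classes $\psi_1,\dots,\psi_n$ are pulled back by $c$. So Proposition \ref{onewall} remains true with descendant insertions, and it can be applied successively for $m=|\beta|,\dots,1$. If $k_m$ markings are added at step $m$, the coefficient is $\prod_m1/k_m!$. Summing instead over all orderings of the new markings gives \eqref{WC}. If $\Theta=1$, every step takes place in Chow groups.

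For genus zero, define $J^m(t)$ by replacing $[\Mb_{0,1+k}(X,\beta)]^{\vir}$ in \eqref{J} with $\Theta\cap[Q^m_{0,1+k}(\beta)]^{\vir}$, and adding $\sum_{0<|\beta|\le m}q^\beta I_\beta$. Then $J^0=J_X$. We claim that
\begin{equation}\label{step}
J^m(t)=J^{m-1}\Big(t+\sum_{|\beta|=m}q^\beta\mu_\beta(-z)\Big).
\end{equation}
Proposition \ref{onewall} applies to every nonempty moduli space on the left. It produces every moduli term on the right, except those of $Q^{m-1}_{0,1}(\beta)$ with $|\beta|=m$. So the difference of the two sides is
\[
\sum_{|\beta|=m}q^\beta\Big(I_\beta-\frac{\mu_\beta(z)}z-\ev_{1*}\frac{\Theta\cap[Q^{m-1}_{0,1}(\beta)]^{\vir}}{z(z-\psi_1)}\Big),
\]
which vanishes by \eqref{mu}. Finally, $J^m(0)$ agrees with $I$ in degrees $|\beta|\le m$. Iterating \eqref{step} gives $I=J_X(\mu(-z))$. \qed

\section{Quasimaps to fiber products}\label{Smoduli}

We drop $g,n,\beta$ from the notation. In each construction below, an object on a glued curve is a pair of objects which agree at the node, and all operations are local on the curve. So the gluing condition holds.

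\subsection{GIT quotients}\label{GIT}
Let $V$ be a representation of a connected reductive group $\G$, with a character for which $V^{ss}=V^s\neq\emptyset$. Suppose that $\G$ acts freely on $V^{ss}$ and that $S=V\git\G$ is projective. Let $\fQ(S)$ be the derived stack of prestable quasimaps $(C,\cP,u)$ of \cite{CKM}, with their monoid of effective classes and $\Theta=1$. Its tangent complex over $\fM$ is $R\Gamma(C,\cT_S)$, where
\[
\cT_S=[\,\cP\times_\G\fg\to\cP\times_\G V\,]\quad\text{in degrees $-1$ and $0$.}
\]
Invariant sections of a power of the character embed $S$ in $\PP^N$ and define $\iota$, which preserves the set of base points.

Locally on the base of a family, we can add markings away from the base points until the curve is stable. Then $\iota$ becomes a base change of a morphism between spaces of stable quasimaps, which are proper and DM \cite{CKM}. So $\fQ(S)$ is a model. The same device shows that the representable morphism $\fQ(S)\to\fM$ is separated.

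Taking $S=\PP^{N'}\times\PP^{N''}$, we see that the Segre product of quasimaps is a proper morphism $\fP\times_\fM\fP\to\fP$.

\subsection{Maps with tails}\label{maps}
Let $Y$ be smooth and projective, with a Novikov monoid $\Gamma_Y$ and the corresponding $\cO_Y(1)$. Fix an input $t=\sum_{\gamma\ne0}q^\gamma t_\gamma(z)$. An object of $\fQ^Y$ over a curve $C$ consists of
\begin{itemize}
\item a contraction $\phi:C'\to C$ of trees of rational curves to smooth unmarked points;
\item an unordered set of distinct smooth points $x_a\in C'$, called \emph{dots}, lying over smooth unmarked points and labelled by classes $\gamma_a\in\Gamma_Y\smallsetminus0$;
\item a map $f:C'\to Y$.
\end{itemize}
Each contracted component on which $f$ is constant must carry at least three nodes or dots. The class of the object is $f_*[C']+\sum\gamma_a$. We put
\[
\Theta:=\prod_a\ev_{x_a}^*t_{\gamma_a}(\psi_{x_a}).
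\]
If $t=0$ we may leave out the dots. The morphism $\iota$ contracts along $\phi$ the bundle $f^*\cO_Y(1)(\sum|\gamma_a|x_a)$ with the sections coming from $Y$. Its base points are exactly the images of the trees and dots, so the initial condition holds.

The stack $\fM'$ of the data $(\phi,x_a,\gamma_a)$ is smooth over $\fM$. Indeed, it is \'etale over a stack of pointed prestable curves $C'$, and every deformation of $C$ lifts because it is trivial near smooth points. We regard $\fQ^Y$ as an open substack of the derived mapping stack over $\fM'$. Its relative tangent complex is $R\Gamma(C,R\phi_*f^*T_Y)$, so it is quasi-smooth.

\begin{Lemma}
The stacks $\fQ^Y$ form a model for $Y$.
\end{Lemma}

\begin{proof}
Only properness remains. Given a family in $\fP$, add markings away from its base points until $C$ is stable. Objects over it are then stable maps to $Y$, with the dots as further markings, whose domains stabilise to $C$ when the map and the dots are forgotten. They satisfy the open condition that trees and dots lie over smooth unmarked points. Since $\fP\to\fM$ is separated, $\iota$ is separated, of finite type and of DM type.

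Now take $(C,L,s)$ over a discrete valuation ring, lifted over the generic point. Let $(C',x_a,f)$ be the stable limit. Its stabilisation is $C$; write $\phi:C'\to C$ for the contraction. Let $U\subset C$ be the complement of the base locus. No dot lies over $U$, since this is true generically. Also $f=s\circ\phi$ on $\phi^{-1}(U)$, since the generic fiber is dense. So a tree contracted to a point of $U$ would be constant and without dots, hence unstable. Thus $\phi$ is an isomorphism over $U$, which contains all nodes and markings. The limit lies in $\fQ^Y$, and it maps to $(C,L,s)$ by separatedness.
\end{proof}

Suppose we are given $Y\to P$ and $d:\Gamma_Y\to\NN^h$ as in Theorem \ref{main}. Contracting the bundles $f^*\cO_j(1)(\sum_a d_j(\gamma_a)x_a)$ with their $n_j$ sections defines a morphism
\begin{equation}\label{toP}
\fQ^Y\longrightarrow\fQ(P).
\end{equation}

\subsection{Subbundles}\label{sub}
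Let $V$ and $\G$ be as in Section \ref{GIT}, and let $E\subset Y\times V$ be a $\G$-invariant subbundle. Put $E^{ss}=E\cap(Y\times V^{ss})$. Let $\fQ^E\subset\fQ^Y\times_\fM\fQ(V\git\G)$ be the derived zero locus of the image of $u$ in
\begin{equation}\label{equations}
R\Gamma\big(C',\phi^*\cP\times_\G f^*(V/E)\big).
\end{equation}
An object defines a map $\tilde f:C'\to[E/\G]$. Since $R\phi_*\cO=\cO$, the tangent complex over $\fM'$ is $R\Gamma(C,R\phi_*\tilde f^*T_{[E/\G]})$, so $\fQ^E$ is quasi-smooth. We define $\iota$ by the Segre product. It is proper because $\fQ^E$ is closed in the product. The class $\Theta$ is defined as before, but now we allow $t_\gamma\in H^*_\G(Y)[z]$, evaluated by $\tilde f$.

This gives a model for $E^{ss}/\G$, with a projection
\begin{equation}\label{toS}
\fQ^E\longrightarrow\fQ(V\git\G).
\end{equation}
For Theorem \ref{grass} we take $V=\bigoplus\Hom(\CC^{r_j},\CC^{n_j})$ and the pullback of the bundle $E$ defined there. Then $V\git\G=S$ and $E^{ss}/\G=Y$.

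\subsection{Fiber products}\label{fp}
Let $Y\to S\leftarrow Z$ be transversal, where $S$ is a product of Grassmannians. Let $\fQ',\fQ''$ be models for $Y,Z$ mapping to $\fQ(S)$ by \eqref{toS}, or by \eqref{toP} if $S=P$. Form the derived fiber product
\[
\fQ:=\fQ'\times_{\fQ(S)}\fQ''.
\]
Let $\iota$ be the Segre product and $\Theta=\Theta'\Theta''$.

\begin{Prop}\label{fpmodel}
The stacks $\fQ$ form a model for $X=Y\times_SZ$.
\end{Prop}

\begin{proof}
By transversality, $X$ is also the derived fiber product. So the initial and gluing conditions follow from those of the three factors. Since $\fQ(S)\to\fM$ is representable and separated, $\fQ$ is closed in $\fQ'\times_\fM\fQ''$. This gives properness.

Quasi-smoothness needs an argument, because $\fQ(S)$ is obstructed in positive genus. The tangent complex of $\fQ'$ over $\fM'$ is $R\Gamma(C,\cT')$, where $\cT'$ has coherent cohomology in degrees at most $1$. The derivative of $\fQ'\to\fQ(S)$ is induced by a map $\cT'\to\cT_S$. This is clear for \eqref{toS}. For \eqref{toP}, compose $f^*T_Y\to f^*T_P$ with the map of Euler complexes given by the canonical sections of the twisting divisors, and apply $R\phi_*$. The same holds for $\fQ''$.

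Hence the tangent complex of $\fQ$ over $\fM'\times_\fM\fM'$ is $R\Gamma(C,\cT)$, where
\[
\cT=\mathrm{Cone}(\cT'\oplus\cT''\to\cT_S)[-1].
\]
As $\cT_S$ lives in degrees at most $0$, the complex $\cT$ lives in degrees at most $1$. Away from the base points it is the pullback of $T_X$, by transversality. So $\mathcal H^1(\cT)$ has finite support, and $H^i(C,\cT)=0$ for $i\ge2$.
\end{proof}

The spaces $Q_{g,n}(X,\beta)$ in Theorem \ref{higher} are those of this model.

\section{The $I$-functions}\label{SI}

\subsection{Maps with tails}\label{Imaps}
For $\fQ^Y$, the space $QG_\beta$ is a union of open parts of the usual graph spaces of $Y$, with the dots as unordered markings. A fixed locus with $l$ dots is a space $\Mb_{0,1+l}(Y,\beta_0)$, taken with all labellings and modulo $\fS_l$. Its normal bundle has Euler class $z(z-\psi_1)$. There are two unstable cases. A constant map contributes $1$, and a constant map with one dot at $0$ contributes $t(-z)/z$. So the $I$-function of $\fQ^Y$ is $J_Y(t)$.

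\subsection{Subbundles}
Let $\kappa$ be a cocharacter of a maximal torus of $\G$. For a representation or a fiberwise $\G$-bundle $W$, put $\br W_\kappa:=\prod_w\br w_{w\cdot\kappa}$. Here $w$ runs over the equivariant Chern roots, with $\lambda$ specialised to the Chern roots $H$ of the tautological $\G$-bundle. Let $W^\kappa$ be the sum of the weight spaces with $w\cdot\kappa\ge0$. Let $\G_\kappa$ be the parabolic subgroup with Lie algebra $\fg^\kappa$, and $\delta_\kappa$ the product of the roots $\alpha$ with $\alpha\cdot\kappa<0$.

We use the following description from \cite{BCK,We}. The fixed locus in the graph space of $\fQ(V\git\G)$ is the disjoint union, over Weyl orbits of cocharacters, of the smooth varieties
\[
S_\kappa=(V^\kappa\cap V^{ss})/\G_\kappa.
\]
A vector $v$ corresponds to the quasimap $x\mapsto\kappa(x)v$, whose class we denote by $\bar\kappa$. The fiber $\cP_0$ at $0$ has equivariant Chern roots $H+\kappa z$.

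A line bundle on $\PP^1$ of degree $c$, with class $w$ at $\infty$, has $H^0$ with weights $w+iz$ for $0\le i\le c$, and $H^1$ with weights $w+iz$ for $c<i<0$. So the moving part of its cohomology has Euler class $\br w_c$ if $c\ge0$, and $w\br w_c$ if $c<0$.

Define $J_{Y,E}$ by \eqref{twist} for any $E$ as in Section \ref{sub}.

\begin{Lemma}\label{Isub}
Let $A=J_{Y,E}(t)$. The contribution to \eqref{Idef} of the fixed loci of $\fQ^E$ of type $(\beta,\kappa)$, pushed forward only to $E^{ss}/\G_\kappa$, is
\[
A_\beta(H+\kappa z)\,\delta_\kappa\br\fg_\kappa/\br E_\kappa.
\]
The $I$-function of $\fQ^E$ is the following sum over all cocharacters:
\begin{equation}\label{IE}
\sum_{\beta,\kappa}q^{(\beta,\bar\kappa)}A_\beta(H+\kappa z)\,\br\fg_\kappa/\br E_\kappa.
\end{equation}
\end{Lemma}

\begin{proof}
For a fixed object, $C'=\PP^1\cup T$ with $T$ attached at $0$ or empty, and $f(\PP^1)$ is a point $y$. Restriction to $\PP^1$ divides the equations \eqref{equations} into two sets. The first says that $u$ is a quasimap to $[E_y/\G]$. The second takes values in
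\[
R\Gamma\big(T,\cP_0\times_\G f^*(V/E)(-0)\big)\cong H^1\big(T,\cP_0\times_\G f^*E(-0)\big).
\]
This is a vector bundle, since $R\Gamma(T,\cO(-0))=0$ and $E$ lies in a trivial bundle. Its fixed and moving parts together contribute its equivariant Euler class. Combined with $\Theta$ and Section \ref{Imaps}, this gives $A_\beta$ at $\lambda=H+\kappa z$.

The fixed quasimaps to the fibers form $(E^\kappa\cap E^{ss})/\G_\kappa$. It is cut out of $E^{ss}/\G_\kappa$ by a regular section of $E/E^\kappa$, so its class is $\prod_{w\cdot\kappa<0}w$. Its virtual normal bundle has Euler class
\[
\br E_\kappa\prod_{w\cdot\kappa<0}w\Big/\big(\delta_\kappa\br\fg_\kappa\big).
\]
This proves the first formula. Pushing forward along the $\G/\G_\kappa$-bundle divides by $\delta_\kappa$ and sums over the Weyl orbit, which gives \eqref{IE}.
\end{proof}

\subsection{Proofs of Theorems \ref{main}, \ref{grass} and \ref{higher}}\label{proofs}
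By Proposition \ref{fpmodel} and Theorem \ref{crit}, it suffices to show that the stated series are the $I$-functions of the fiber product models.

For a product of Grassmannians, $S_\kappa$ is empty unless all $\kappa_{j,i}\ge0$. In that case it is the flag bundle $V^{ss}/\G_\kappa$ over $S$, and its normal bundle $N_\kappa$ has
\[
e_{\CC^*}(N_\kappa)=\br V_\kappa/\big(\delta_\kappa\br\fg_\kappa\big).
\]
Let $Y_\kappa,Z_\kappa,X_\kappa$ be the pullbacks of $S_\kappa$. Then $Y_\kappa$ and $Z_\kappa$ are smooth and transversal over $S_\kappa$, with fiber product $X_\kappa$.

A fixed locus of $\fQ$ is a derived fiber product $F=F'\times_{S_\kappa}F''$ of fixed loci of the factors. If $\Delta$ is the diagonal of $S_\kappa$, then
\begin{equation}\label{split}
[F]^{\vir}=\Delta^!\big([F']^{\vir}\times[F'']^{\vir}\big),\qquad N_F^{\vir}=N^{\vir}_{F'}+N^{\vir}_{F''}-N_\kappa.
\end{equation}
Since $\Delta^!$ commutes with pushforward, the contribution of $F$ on $X_\kappa$ is the product of three classes: the contribution of $F'$ on $Y_\kappa$, that of $F''$ on $Z_\kappa$, and $e_{\CC^*}(N_\kappa)$.

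For Theorem \ref{main}, use $\fQ^Y$ and $\fQ^Z$ with the inputs of $A$ and $B$. Here $\kappa=d(\beta)=d(\gamma)$ and $S_\kappa=P$. The three classes are $A_\beta$, $B_\gamma$ and $\prod_j\br{H_j}_{d_j}^{\,n_j}$. So $I=A\star B$.

For Theorem \ref{grass}, use the models of Section \ref{sub}. By Lemma \ref{Isub} the product is
\[
A_\beta(H+\kappa z)\,B_\gamma(H+\kappa z)\,\delta_\kappa\br\fg_\kappa\br V_\kappa/\br E_\kappa^2.
\]
Pushing forward to $X$ removes $\delta_\kappa$ and sums over the Weyl orbit. This is the stated series. \qed

\subsection{$K$-theory}
Let $K(X)$ be the Grothendieck group of vector bundles, and $\LL_i$ the cotangent lines. For $t\in K(X)[y^{\pm1}][\![\Gamma]\!]$ with no $q^0$-term, the permutation-equivariant $J$-function \cite{G} is defined by
\[
(1-y)J^K_X(t)=1-y+t(y)+\sum_{k,\beta}q^\beta\,\ev_{1*}\left(\frac{\cO^{\vir}_{\Mb_{0,1+k}(X,\beta)}\otimes\bigotimes_{i=2}^{k+1}\ev_i^*t(\LL_i)}{1-y\LL_1}\right)^{\fS_k}.
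\]
Here $\fS_k$ permutes the last $k$ markings and the tensor factors, and invariants are taken after pushing forward.

\begin{Thm}\label{K}
In the setting of Theorem \ref{main}, let $A$ and $B$ be values of $J^K_Y$ and $J^K_Z$. Then
\[
\sum_{(\beta,\gamma)\in\Gamma}q^{(\beta,\gamma)}A_\beta B_\gamma\prod_j\prod_{i=1}^{d_j(\beta)}\big(1-y^i\cO_j(-1)\big)^{n_j}
\]
is a value of $J^K_X$.
\end{Thm}

\begin{proof}
We use the same spaces, with $y=[T_0^*\PP^1]$. Represent the coefficients of the inputs by perfect complexes, and let $\Theta$ be their tensor product over the dots. Define $I^K$ by \eqref{Idef}, using virtual structure sheaves and $\Lambda_{-1}(N^{\vir\vee})$. Section \ref{Imaps} and \eqref{split} show that $I^K$ is the displayed series.

Let $\partial\subset\cR_\beta$ be the divisor $v=0$, and put $\mu^K_\beta:=\ev_{1*}(\Theta\otimes\cO^{\vir}(-\partial))$. This lies in $K(X)[y^{\pm1}]$, with $y=[\Lambda^\vee]$. The virtual normal bundles in Lemma \ref{tails} are here two-term complexes of vector bundles, so localisation \cite{KiS} applies. The normal bundle of $\partial$ is $y\LL_1$, and $\cO(-\partial)$ is equivariantly trivial off $\partial$. Thus \eqref{mu} becomes
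\[
\mu^K_\beta=(1-y)I^K_\beta-\ev_{1*}\frac{\Theta\otimes\cO^{\vir}_{Q^{m-1}_{0,1}(\beta)}}{1-y\LL_1}.
\]

The structure sheaves of the fibers of $\fD$ over $0$ and $\infty$ have the same class. Let $\mathcal I_k\subset\cO_{\tau^{-1}(0)}$ be the ideal of the union of the images of $\nu_0,\dots,\nu_{k-1}$. By \eqref{eqs}, it is generated by the products of $k$ distinct $v_i$. The quotient $\mathcal I_k/\mathcal I_{k+1}$ is the pushforward from $[\fD_k/\fS_k]$ of the ideal $(v_1\cdots v_k)$.

Pull this filtration back to $D$, and apply derived base change and the K\"unneth formula to \eqref{glued}. We obtain Proposition \ref{onewall} with insertions $\mu^K_{\beta_i}(\LL_{n+i})$, and with $\fS_k$-invariants in place of $1/k!$. Everything is equivariant for permutations of the first $n$ markings. For complexes $t,t'$ we have
\[
(t\oplus t')^{\otimes l}=\bigoplus_k\mathrm{Ind}_{\fS_{l-k}\times\fS_k}^{\fS_l}\big(t^{\otimes(l-k)}\otimes t'^{\otimes k}\big).
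\]
So the terms match exactly as in the proof of \eqref{step}, and iteration gives $I^K=J^K_X(\sum q^\beta\mu^K_\beta)$.
\end{proof}

\section{Applications}\label{Sapp}

\subsection{Flag bundles}\label{flags}
Let $X\to Y$ be the bundle of flags of ranks $r_1<\dots<r_\ell$ in $\bigoplus_{j=1}^hL_j$. After twisting by an ample bundle, we may assume that $L_j$ is the pullback of $\cO_j(1)$ under some $Y\to P$. Then $X=Y\times_PZ$, where $Z$ is the flag bundle of $\bigoplus\cO_j(1)$. By \cite[Section 4.2]{O} we have $Z=V\git\G$, with $r_{\ell+1}=h$ and
\[
V=\bigoplus_j\CC^{n_j}\oplus\bigoplus_{i=1}^\ell\Hom(\CC^{r_i},\CC^{r_{i+1}}),\qquad\G=(\CC^*)^h\times\prod_{i=1}^\ell GL_{r_i}.
\]
Theorem \ref{crit} and \eqref{IE}, over a point, show that $B=\sum q^{\bar\kappa}\br\fg_\kappa/\br V_\kappa$ lies in $\cL_Z$. In $A\star B$ the factors coming from $\bigoplus\CC^{n_j}$ cancel. So for every $A\in\cL_Y$,
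\[
\sum_{\beta,\kappa}q^{(\beta,\bar\kappa)}A_\beta\prod_{i=1}^\ell\frac{\prod_{l\ne l'}\br{H_{i,l}-H_{i,l'}}_{\kappa_{i,l}-\kappa_{i,l'}}}{\prod_{l,l'}\br{H_{i,l}-H_{i+1,l'}}_{\kappa_{i,l}-\kappa_{i+1,l'}}}\ \in\ \cL_X.
\]
Here $H_{i,l}$ are the Chern roots of the dual tautological bundles, $H_{\ell+1,j}=-c_1(L_j)$ and $\kappa_{\ell+1,j}=-d_j(\beta)$. Taking for $A$ the big $J$-function of $Y$ and applying the divisor equation gives \cite[Theorem 1.1]{O}. Toric fibers give Brown's theorem in the same way.

For a non-split subbundle $W\subset\cO_Y^{\oplus N}$, take $E=\bigoplus_{i<\ell}\Hom(\CC^{r_i},\CC^{r_{i+1}})\oplus\Hom(\CC^{r_\ell},W)$. Then \eqref{IE} is the series of \cite{CKo}, which lies in $\cL_X$ by Theorem \ref{crit}.

\subsection{The Fano range}
The following extends Elezi's prediction $I=J$ to fiber products.

\begin{Cor}
In Theorem \ref{main}, take $\Gamma_Y=\Eff(Y)$ and $\Gamma_Z=\Eff(Z)$. Suppose that
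\[
c_1(Y)\cdot\beta+c_1(Z)\cdot\gamma-\sum_jn_jd_j(\beta)\ \ge\ 2
\]
for all nonzero $(\beta,\gamma)\in\Gamma$. Then $J_X(0)=J_Y(0)\star J_Z(0)$. In the range of Theorem \ref{higher}, with zero inputs, the descendant invariants of the spaces $Q_{g,n}$ are the Gromov--Witten invariants of $X$.
\end{Cor}

\begin{proof}
Give $z$ degree $1$ and cohomology its complex degree. Each nonconstant coefficient of $J_Y(0)\star J_Z(0)$ is homogeneous of degree at most $-2$. Hence $\mu=0$.
\end{proof}

\subsection{Other bases}
Write $J_Y(0)=\sum q^\beta J_{Y,\beta}$.

\begin{Prop}\label{sharp}
Let $S=\Gr(r,n)$ with $2\le r\le n-2$. There are no classes $K_d\in H^*(S,\QQ)[z^{\pm1}]$ such that
\[
\sum_{d(\beta)=d(\gamma)}q^{(\beta,\gamma)}J_{Y,\beta}\,J_{Z,\gamma}\,K_{d(\beta)}\ \in\ \cL_{Y\times_SZ}
\]
for all transversal $Y\to S\leftarrow Z$.
\end{Prop}

\begin{proof}
We compare the $H^0$-components of the coefficients of degree one. By \eqref{J}, this component for a point of $\cL_X$ differs from that for $J_X(0)$ by an element of $z^{-1}\QQ[z]$. For a Grassmannian of positive dimension, of subspaces of $\CC^a$, the component for $J(0)$ is a positive multiple of $z^{-a}$. Indeed, the lines through a point form a variety of dimension $a-2$ on which $\psi_1$ is ample.

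Let $k(z)$ be the $H^0$-component of $K_1$. First take $Y=S$ and $Z$ a line, so that $X=\PP^1$. Then $(cz^{-n}k(z)-1)z^{-2}\in z^{-1}\QQ[z]$ for some $c>0$. So $z^n$ occurs in $k(z)$.

Next take $Y=\Gr(r,n-1)$ and $Z=\Gr(r,r+1)$ in general position. Both have positive dimension, and they meet transversally in one point. Then $z^{-n-r}k(z)\in z^{-1}\QQ[z]$, so $k(z)\in z^{n+r-1}\QQ[z]$. This is a contradiction since $r\ge2$.
\end{proof}

\end{document}
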